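\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Kawasaki dynamics]{Gaussian profile of the convergence to
equilibrium for Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{primary 60K35; secondary 60J27, 82C22}

\keywords{Lattice gases, cutoff profile, Boltzmann-Gibbs principle,
non-gradient systems, quantitative homogenization}

\begin{abstract}
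We determine the law of the Kawasaki dynamics on a torus of side $N$
at the moment it reaches equilibrium. In total variation, this law is
asymptotically an explicit exponential tilt of the canonical Gibbs
measure. In particular, the cutoff window has order $N^2$ and the
profile is Gaussian. The result holds in every dimension, from
arbitrary initial configurations, for uniformly mixing lattice gases,
among them the Ising model at every $\beta<\beta_c$. It follows from a
non-equilibrium Boltzmann-Gibbs principle whose errors are summable in
time, and from a rate of convergence in the fluctuation-dissipation
equation for non-product Gibbs measures.
\end{abstract}

\maketitle

\section{Introduction}

A conservative particle system relaxes slowly, since mass must be
carried over macroscopic distances. The last stage of this relaxation
is expected to be described completely by linear fluctuating
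hydrodynamics. For the symmetric simple exclusion process, duality
reduces such questions to the study of finitely many particles. Landim
\cite{la} proved Gaussian bounds for their transition probabilities
and deduced a Boltzmann-Gibbs principle out of equilibrium in
dimension one. On the torus, the limit of the total variation distance
to equilibrium was found by Lacoin \cite{lac} for $d=1$ and by Chen
\cite{ch} for $d\ge2$.

Much less is known when particles interact, as in the Kawasaki
dynamics of the Ising model. There is no duality, the invariant
measures are not product, and the current is not a gradient. Under
mixing conditions, the relaxation time and the logarithmic Sobolev
constant in a cube have order $N^2$ \cite{luy,y,cmr}, which bounds the
mixing time by $CN^2\log N$, and Varadhan and Yau \cite{vy} derived
the hydrodynamic equation. The non-equilibrium Boltzmann-Gibbs
principles of Chang and Yau \cite{cy} ($d=1$), Jara and Menezes
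\cite{jm} and Landim and Sethuraman \cite{ls} ($d\le3$) concern
gradient dynamics, on bounded macroscopic time intervals, started
close to a product measure.

In this article we confirm the prediction for the final stage of the
Kawasaki dynamics, in all dimensions and from all initial
configurations.

Consider a Hamiltonian $\mc H(\eta)=\sum_AJ_A\prod_{x\in A}\eta(x)$ on
$\{0,1\}^{\bb Z^d}$ and the generator
$$
Lf=\sum_b c_b\nabla_bf\,,\qquad \nabla_bf(\eta)=f(\eta^b)-f(\eta)\,.
$$
The sum runs over nearest neighbor bonds, and $\eta^b$ is obtained by
exchanging the occupation variables at the ends of $b$. The rates are
positive and satisfy $c_b(\eta)=c_b(\eta^b)e^{-\nabla_b\mc H(\eta)}$.
For some $r_0\ge1$, $J_A$ vanishes if the diameter of $A$ exceeds
$r_0$, and $c_b$ depends only on the sites within distance $r_0$ of
$b$. Interaction and rates are invariant under the translations
$\tau_x$ and the other symmetries of $\bb Z^d$.

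Let $\mu_V^{\zeta,\lambda}$ be the Gibbs measure in a finite set $V$
with boundary condition $\zeta$ and weight
$\exp\{-\mc H+\sum_x\lambda_x\eta(x)\}$. We assume that there are
$c,C>0$ such that the covariances satisfy
\begin{equation}\label{M}
\big|\mu_V^{\zeta,\lambda}[\eta(x);\eta(y)]\big|\le Ce^{-c|x-y|}
\quad\text{for all } V,\ \zeta,\ \lambda\in\bb R^V,\ x,y\in V .
\end{equation}
This is classical for $d=1$ and at high temperature. For the
ferromagnetic Ising model it holds for every $\beta<\beta_c$ in every
dimension, because truncated correlations are largest at zero field
\cite{dss}, where they decay exponentially \cite{abf}.

Under \eqref{M}, each constant $\lambda$ determines a unique infinite
volume Gibbs measure $\mu^\lambda$. Fix $0<\rho<1$ and let
$\mu=\mu^{\lambda_\rho}$ be the one with density $\rho$. Write
$b_i=\{0,e_i\}$, introduce the formal sums $X_k=\sum_xx_k\eta(x)$ and
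$\Gamma_F=\sum_x\tau_xF$, and set
$$
\chi=\sum_x\mu[\eta(0);\eta(x)]\,,\qquad
\sigma=\inf_F\frac12\sum_{i=1}^d
\mu\big[c_{b_i}\{\nabla_{b_i}(X_1+\Gamma_F)\}^2\big]\,,
$$
where $F$ ranges over cylinder functions. The diffusion coefficient is
$D=D(\rho)=\sigma/\chi$. It is positive \cite{vy}.

Let $\Omega_N$ be the set of configurations on the discrete torus
$\bb T^d_N$ with $k_N=\lfloor\rho N^d\rfloor$ particles, $\nu=\nu_N$
the canonical Gibbs measure on $\Omega_N$, and $\eta_t$ the process
with generator $N^2L$. Denote by $f_t$ the density of the law of
$\eta_t$ with respect to $\nu$, and let $H(f)=\nu[f\log f]$. The
density field is
$$
Y(\varphi)=N^{-d/2}\sum_x\varphi(x/N)\,[\eta(x)-\rho]\,,
$$
and $Y_t(\varphi)$ is its value at $\eta_t$.

A sequence of configurations has profile $u_0:\bb T^d\to[0,1]$ if its
empirical measures converge weakly to $u_0(x)dx$. By \cite{vy}, the
empirical measure at each fixed time $t$ then converges in probability
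to $u_t(x)dx$, where $u$ is the weak solution of
\begin{equation}\label{hyd}
\partial_tu=\nabla\cdot\big(D(u)\nabla u\big)
\end{equation}
with initial condition $u_0$. (Since $D$ is scalar, the $H^{-1}$
distance between two solutions decreases, so that $u$ is unique.) Let
$\Pi$ be the orthogonal projection of $L^2(\bb T^d)$ on the span of
$\cos2\pi x_i$, $\sin2\pi x_i$, $1\le i\le d$, and put
$$
\gamma=4\pi^2D\,,\qquad t_N=\frac d{2\gamma}\log N\,.
$$

\begin{theorem}\label{main}
Let $d\ge1$, assume \eqref{M}, and start the process from any sequence
of configurations in $\Omega_N$ with profile $u_0$. The limit
$\mc A=\mc A(u_0)=\lim_{t\to\infty}e^{\gamma t}\,\Pi u_t$ exists, and
for every $s\in\bb R$,
$$
\lim_{N\to\infty}\Big\Vert f_{t_N+s}-\exp\Big\{
\frac{e^{-\gamma s}}{\chi}Y(\mc A)
-\frac{e^{-2\gamma s}}{2\chi}\Vert\mc A\Vert_2^2\Big\}
\Big\Vert_{L^1(\nu)}=0\,.
$$
The total variation distance between $f_{t_N+s}\nu$ and $\nu$
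converges to $\erf(e^{-\gamma s}\Vert\mc A\Vert_2/\sqrt{8\chi})$, and
$H(f_{t_N+s})$ converges to $e^{-2\gamma s}\Vert\mc A\Vert_2^2/2\chi$.
\end{theorem}

Let $d_N(t)$ be the largest total variation distance to $\nu$ at time
$t$, over all initial configurations. Let $\mc A_*$ be the supremum of
$\Vert\mc A(u_0)\Vert_2$ over all profiles of mass $\rho$.

\begin{corollary}\label{worst}
We have $0<\mc A_*<\infty$ and, for every $s\in\bb R$,
$$
\lim_{N\to\infty}d_N(t_N+s)
=\erf\Big(\frac{\mc A_*\,e^{-\gamma s}}{\sqrt{8\chi}}\Big)\,.
$$
\end{corollary}

In microscopic units, the mixing time is thus determined up to
$o(N^2)$. The nonlinearity of \eqref{hyd} survives only in the
amplitude $\mc A$. For simple exclusion $\mc A=\Pi u_0$, and one finds
the profiles of \cite{lac,ch}.

The main difficulty is that the process has to be followed during a
macroscopic time of order $\log N$, while the density perturbation
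falls from order $1$ to order $N^{-d/2}$. An error $o(1)$ in the decay
rate would change the amplitude by a factor $N^{o(1)}$. To see the
window, the errors must be \emph{summable} in time. This requires a
rate in Varadhan's fluctuation-dissipation equation. Funaki, Gu and
Wang \cite{fgw} obtained a polynomial rate for the variational formula
in the case of Bernoulli measures, and left Gibbs measures for future
work. Theorem \ref{fd} gives, for Gibbs measures, the rate
$\exp\{-c(\log\ell)^{1/3}\}$. This is weaker than polynomial, but it
is enough.

Several ideas come from earlier work. Lee and Yau \cite{ly} related
the time to stationarity to the hydrodynamic equation. Bounding a
homogenization error by the increment of a monotone quantity between
two scales is the strategy of Armstrong and Smart \cite{as}. Lemma
\ref{loc} is a resolvent version of the cutoff estimate of Janvresse,
Landim, Quastel and Yau \cite{jlqy}. The two substantial results used
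without proof are the hydrodynamic limit \eqref{hyd} and the
logarithmic Sobolev inequality \eqref{lsi} in cubes.

\section{Entropy estimates for Gibbs measures}

This section shows that the entropy is controlled by a small multiple
of the Dirichlet form and finitely many Fourier modes. Below, $c$ and
$C$ are positive constants which may change from line to line, $N$ is
large, and distances are taken in the supremum norm. Let
$\Lambda_r=\{-r,\dots,r\}^d$, $S_V=\sum_{x\in V}\eta(x)$ and
$$
\mf D(g)=\frac{N^2}2\sum_b\nu\big[c_b(\nabla_bg)^2\big]\,.
$$
Denote by $\mc T$ the orthonormal family of non-constant functions
$\sqrt2\cos(2\pi k\cdot x)$, $\sqrt2\sin(2\pi k\cdot x)$.

\begin{proposition}\label{ent}
For each $\eps>0$ there are a finite set $\Phi\subset\mc T$ and a
constant $C_\eps$ such that every density $f$ with respect to $\nu$
satisfies
\begin{equation}\label{ent1}
H(f)\le\eps\,\mf D(\sqrt f)
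+C_\eps\Big(1+\sum_{\varphi\in\Phi}\nu[fY(\varphi)^2]\Big)\,.
\end{equation}
Moreover,
\begin{equation}\label{ent2}
H(f)\le C\big(1+\mf D(\sqrt f)\big)\,.
\end{equation}
\end{proposition}

The proof closes the section. We first collect consequences of
\eqref{M}. The odds ratio of the pair $\eta(x),\eta(y)$ does not
depend on $\lambda_x,\lambda_y$, and its logarithm is bounded.
Choosing $\lambda_x,\lambda_y$ so that both means equal $1/2$, we see
that this logarithm is $O(e^{-c|x-y|})$. The same holds after
conditioning on other sites. Flipping sites one at a time, we obtain,
for $P=\mu_V^{\zeta,\lambda}$ and disjoint $A,B\subset V$,
\begin{equation}\label{mix}
\Big|\log\frac{P(\eta_A,\eta_B)}{P(\eta_A)P(\eta_B)}\Big|
\le C\sum_{x\in A,\,y\in B}e^{-c|x-y|}\,.
\end{equation}
Thus a conditional law of $\eta_A$ changes by a factor
$\exp\{O(|A|e^{-cr})\}$ when the conditioning is modified at distance
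more than $r$ from $A$. It follows that \eqref{M} and \eqref{mix}
extend to the torus and to infinite volume. We refer to these facts as
\emph{mixing}. They imply the hypotheses of \cite{vy,y,cmr}. By
\cite{y,cmr}, the canonical measure $P$ in a cube $\Lambda$ of side
$\ell$ satisfies
\begin{equation}\label{lsi}
P[f\log f]\le C\ell^2\sum_{b\subset\Lambda}
P\big[c_b(\nabla_b\sqrt f)^2\big]
\end{equation}
for all densities $f$, uniformly in the boundary condition and the
number of particles. It therefore also satisfies the Poincar\'e
inequality with constant $C\ell^2$.

We omit $\lambda$ from the notation when it equals $\lambda_\rho$, and
write $\mu_N$ for the corresponding grand canonical measure on the
torus. In the next lemma $V$ may be a subset of $\bb Z^d$ or of
$\bb T^d_N$.

\begin{lemma}\label{gibbs}
Let $P=\mu_V^{\zeta,\lambda}$ and $v=\sum_{x\in V}e^{-|\lambda_x|}$.
\begin{enumerate}
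\item[(a)] The variance of $S_V$ is at most $Cv$. The variance of
$X=\sum G_x\eta(x)$ is at most $C\sum G_x^2$, and at least
$c\sum G_x^2$ if $\max_x|\lambda_x-\lambda_\rho|\le1$. Also,
$\log P[e^{X-P[X]}]\le C\sum G_x^2$.
\item[(b)] If $|g|\le1$ depends only on $\eta_A$ and $|t_x|\le\pi$,
$$
\big|P[g\,e^{i\sum t_x\eta(x)}]\big|\le
\exp\Big\{-c\sum_{x\in V\setminus A}e^{-|\lambda_x|}t_x^2\Big\}\,.
$$
In particular, $P(S_V=n)\le Cv^{-1/2}$.
\item[(c)] There is $v_0$ such that $P(S_V=n)\ge cv^{-1/2}$ whenever
$v\ge v_0$ and $P[S_V]$ equals the integer $n$.
\item[(d)] If $\lambda=\lambda_\rho$ and $0\le n\le|V|$, then
$$
P(S_V=n)\ge c|V|^{-1/2}\exp\{-C(n-P[S_V])^2/|V|\}\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By mixing, $|P[\eta(x);\eta(y)]|\le Ce^{-|\lambda_x|}e^{-c|x-y|}$.
This gives the upper bounds on variances. As they hold for all
$\lambda$, they give the exponential moment as well.

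Condition now on the sites outside a translate of a sublattice of
spacing $r_0+1$ (on the torus, outside one class of a partition into
boundedly many sets with that spacing). The remaining variables are
independent, with variances of order $e^{-|\lambda_x|}$. Choosing the
class which carries the largest part of the relevant sum, we get the
lower bound in (a) and assertion (b). Under the same conditioning
$S_V$ has variance of order $v$, and by (a) its conditional mean lies
within $C\sqrt v$ of $n$ with probability at least $1/2$. Hence (c)
follows from the local limit theorem for sums of independent Bernoulli
variables.

In (d) we may suppose that $|V|$ is large and $|n-P[S_V]|/|V|$ is
small, because each configuration has probability at least
$e^{-C|V|}$. By (a) there is $z$, $|z|\le C|n-P[S_V]|/|V|$, such that
$S_V$ has mean $n$ at chemical potential $\lambda_\rho+z$. Apply (c)
to this measure. By Jensen's inequality, removing the tilt costs at
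most a factor $\exp\{z(n-P[S_V])\}$.
\end{proof}

In particular, $\mu_N(S_{\bb T^d_N}=k_N)$ has order $N^{-d/2}$. By
(b), $\nu\le C\mu_N$ on events depending on a set which misses a
quarter of the torus. Splitting the torus in two halves and using
Schwarz inequality, we find that $\nu[e^{\theta Y(G)}]\le
C\exp\{C\theta^2\Vert G\Vert_N^2\}$, where
$\Vert G\Vert_N^2=N^{-d}\sum_xG(x/N)^2$. The entropy inequality then
yields
\begin{equation}\label{lin}
\nu[fY(G)^2]\le C\Vert G\Vert_N^2\,(1+H(f))\,.
\end{equation}
For cylinder functions, $\Vert\cdot\Vert_2$ is the norm of $L^2(\mu)$.

\begin{lemma}\label{conc}
Let $W$ be supported in $\Lambda_m$, $r_0\le m\le\sqrt N$, with
$\mu[W]=0$. Let $X=N^{-d/2}\sum_xG_x\tau_xW$ with $|G_x|\le1$, and
$h=1+H(f)$. Then
\begin{align}
\nu[f|X|]&\le Cm^{d/2}\Vert W\Vert_2\sqrt h+C\Vert W\Vert_\infty
\big(m^dN^{-d/2}h+e^{-cm}N^{d/2}\big)\,,\label{c1}\\
\nu[fX^2]^{1/2}&\le C\Vert W\Vert_\infty
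\big(m^{d/2}\sqrt h+e^{-cm}N^{d/2}\big)\,.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Divide the sites into $Cm^d$ classes, with mutual distances larger
than $6m$ inside each class, and separate the classes by H\"older's
inequality. For a single class we may replace $\nu$ by $C\mu_N$. Given
the configuration outside the cubes $x+\Lambda_{2m}$, the $\tau_xW$
are independent, and by mixing their laws are $Ce^{-cm}$-close to the
law under $\mu$. Since $e^y\le1+y+y^2$ for $|y|\le1$,
$$
\log\nu[e^{\theta X}]\le C+C|\theta|e^{-cm}N^{d/2}\Vert W\Vert_\infty
+C\theta^2m^d\Vert W\Vert_2^2
$$
for $|\theta|\le cN^{d/2}m^{-d}/\Vert W\Vert_\infty$. The entropy
inequality, optimized in $\theta$, gives \eqref{c1}. With
$\Vert W\Vert_\infty$ in place of $\Vert W\Vert_2$ the bound holds for
all $\theta$, since $|X|\le N^{d/2}\Vert W\Vert_\infty$. This gives
\eqref{c2}.
\end{proof}

Let $E_r$ be the expectation under the canonical measure in
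$\Lambda_r$, that is, the conditional expectation given
$S_{\Lambda_r}$ and the configuration outside $\Lambda_r$. Call a
cylinder function $h$ \emph{neutral} if $\mu^\lambda[h]=0$ for every
$\lambda\in\bb R$.

\begin{lemma}\label{ens}
Let $h$ be supported in $\Lambda_r$, with $|h|\le1$.
\begin{enumerate}
\item[(a)] If $h$ is neutral, $\Vert E_{2r}h\Vert_\infty\le
Ce^{-c\sqrt r}$.
\item[(b)] If $\mu[h]=\sum_x\mu[h;\eta(x)]=0$, $r\ge2$ and
$m\ge r^3$, then
$$
\Vert E_mh\Vert_2\le C(r^{2d}m^{-d}+e^{-cr})\log^3m\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r$ is large.

(a) Let $V=\Lambda_{2r}$. Letting $\lambda\to\pm\infty$ shows that $h$
vanishes on the empty and on the full configuration. Fix therefore
$\zeta$ and $0<n<|V|$, and choose a constant $\lambda$ for which $S_V$
has mean $n$ under $P=\mu_V^{\zeta,\lambda}$. Then $P(S_V=n)\ge
cr^{-C}$. This follows from Lemma \ref{gibbs}(c) if $v\ge v_0$.
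Otherwise $\min(n,|V|-n)$, which has order $v$, is bounded, and a
single configuration already has such a probability.

The function $\Psi(z)=P[he^{z(S_V-n)}]$ is entire, and by Lemma
\ref{gibbs}(a) $|\Psi(z)|\le e^{Cv|z|^2}$ for $|z|\le2\pi$. For real
$z$ we gain the factor $|\mu_V^{\zeta,\lambda+z}[h]|\le Ce^{-cr}$. Put
$t_0=\min(\pi,r^{1/4}v^{-1/2})$. In the disc of radius $2t_0$ we have
$|\Psi|\le e^{C\sqrt r}$, and on its real diameter
$|\Psi|\le Ce^{-cr}$. The two constants theorem in each half disc
gives $|\Psi(it)|\le Ce^{-cr}$ for $|t|\le t_0$. For $t_0<|t|\le\pi$,
Lemma \ref{gibbs}(b) gives $|\Psi(it)|\le e^{-c\sqrt r}$. Fourier
inversion concludes the proof.

(b) By mixing, $h$ and $hS_{\Lambda_{2r}}$ have mean $O(e^{-cr})$
under every $\mu^\zeta_{\Lambda_{2r}}$. Thus, for complex $w$ with
$|w|\le r^{-d}$,
\begin{equation}\label{taylor}
\big|\mu^\zeta_{\Lambda_{2r}}[h\,e^{wS_{\Lambda_{2r}}}]\big|
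\le C(r^{2d}|w|^2+e^{-cr})\,.
\end{equation}
Let $V=\Lambda_m$ and $|n-\mu_V^\zeta[S_V]|\le m^{d/2}\log m$. The
other values of $n$ have total probability at most $2e^{-c\log^2m}$.
Choose $z=O(m^{-d/2}\log m)$ so that $S_V$ has mean $n$ under
$P=\mu_V^{\zeta,\lambda_\rho+z}$. For $|t|\le m^{-d/2}\log m$,
conditioning on the outside of $\Lambda_{2r}$ and using \eqref{taylor}
with $w=z+it$ gives
$|P[he^{itS_V}]|\le C(r^{2d}m^{-d}\log^2m+e^{-cr})$. For the remaining
$t$ in $[-\pi,\pi]$ we have the bound $e^{-c\log^2m}$. Integrate in
$t$ and divide by $P(S_V=n)\ge cm^{-d/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ent}]
Cut $\bb T^d$ into $k=M^d$ equal cubes, $M\ge20$. Let
$A_1,\dots,A_k$ be the corresponding blocks of $\bb T^d_N$, numbered
so that consecutive blocks share a face. Let $B_i$ be the union of
$A_i$ and the blocks touching it, and
\begin{equation}\label{blocks}
A_{<i}=\bigcup_{j<i}A_j\,,\qquad V_i=B_i\setminus A_{<i}\,,\qquad
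U_i=V_i\setminus A_i\,.
\end{equation}
The set $U_i$ contains a block unless $i=k$. With $P=f\nu$,
$$
H(f)\le C-\frac d2\log N+\sum_iP\Big[\log
\frac{P(\eta_{A_i}|\eta_{A_{<i}})}
{\mu_N(\eta_{A_i}|\eta_{A_{<i}})}\Big]\,.
$$
Replace $A_{<i}$ by the larger set $V_i^c$. In the numerator this
increases the expectation, since conditioning reduces Shannon entropy.
In the denominator it costs $o(1)$, by mixing. The $i$-th term becomes
$$
P\Big[\log\frac{P(\eta_{A_i}|\eta_{V_i^c})}
{\nu(\eta_{A_i}|\eta_{V_i^c})}\Big]
+P\Big[\log\frac{\mu^\eta_{U_i}(S_{U_i}=S_{U_i}(\eta))}
{\mu^\eta_{V_i}(S_{V_i}=S_{V_i}(\eta))}\Big]\,.
$$
The first expectation is at most the conditional relative entropy in a
cube of side $4N/M$ containing $B_i$. By \eqref{lsi}, its sum over $i$
is at most $CM^{-2}\mf D(\sqrt f)$. Set
$Y_i(G)=Y(G1_{V_i})-\mu^\eta_{V_i}[Y(G1_{V_i})]$. By Lemma
\ref{gibbs}(b),(d), the second expectation is at most
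$C+C_MP[Y_i(1)^2]$, plus $(d/2)\log N$ when $i=k$. The logarithms
cancel, and
$$
H(f)\le CM^{-2}\mf D(\sqrt f)+C_M+C_M\sum_iP[Y_i(1)^2]\,.
$$

Lemma \ref{gibbs}(a), applied conditionally, shows that \eqref{lin}
holds for $Y_i(G)$, with $\Vert G1_{V_i}\Vert_N$ on the right. Take a
smooth $G_i$, compactly supported in the interior of the macroscopic
region corresponding to $V_i$, and close to its indicator in $L^2$. By
mixing, $Y_i(G_i)=Y(G_i)+o(1)$ uniformly. Approximate $G_i$ uniformly
by a trigonometric polynomial. By \eqref{lin}, the two approximations
can be made so accurate that their total cost is at most
$(1+H(f))/2$. Since $|Y(1)|\le1$, this proves \eqref{ent1}.

For \eqref{ent2} it suffices to bound $\nu[fY(\varphi)^2]$ by
$C_\varphi(1+\mf D(\sqrt f))$ for $\varphi\in\mc T$. Since
$\varphi(\cdot/N)$ is an eigenfunction of the discrete Laplacian
$\Delta$, a partition of unity writes $Y(\varphi)$ as a bounded
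combination of functions $X=N^{2-d/2}\sum_x\psi(x/N)\Delta\eta(x)$,
with $\psi$ smooth and supported in a cube of side $1/4$. Consider the
canonical measures in the concentric cube of side $N/2$. Under each of
them $X$ has mean $o(1)$, by Lemma \ref{ens}(a). As
$\sum_b(\nabla_bX)^2\le CN^{-2}$, \eqref{lsi} and Herbst's argument
show that $e^{cX^2}$ has bounded mean. The entropy inequality in this
cube, followed by \eqref{lsi}, gives the claim.
\end{proof}

\section{Boltzmann-Gibbs principle}\label{sbg}

We now replace the drift of the density field by its linearization,
with an error which is summable in time. Write
$b_t=N^{d/2}e^{-\gamma t}$, so that $b_{t_N+s}=e^{-\gamma s}$, and
$H_t=H(f_t)$. For $\varphi\in\mc T$ define $\gamma_\varphi\ge\gamma$
by $D\Delta\varphi=-\gamma_\varphi\varphi$.

Fix a constant $B$. We allow the process to start at a time
$0\le T\le t_N$ from any density such that
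\begin{equation}\label{adm}
\log\Vert f_T\Vert_{L^2(\nu)}\le B\,b_T^2\,.
\end{equation}
For $T=0$ and $B$ large this covers all initial states. Constants may
depend on $B$ and $\varphi$, but not on $T$ or $N$. The $L^2$ norm
under the law of the process is denoted by $\Vert\cdot\Vert_{\bb P}$.

\begin{proposition}\label{bg}
There is $T_0$ such that, for $\max(T,T_0)\le t\le2t_N$, $0\le u\le1$
and $\varphi\in\mc T$,
$$
Y_{t+u}(\varphi)=e^{-\gamma_\varphi u}Y_t(\varphi)
+\int_t^{t+u}e^{-\gamma_\varphi(t+u-r)}dM_r(\varphi)+R\,.
$$
Here $M(\varphi)$ is a martingale on $[t,t+1]$ whose increment has
variance at most $C$, and
$$
\Vert R\Vert_{\bb P}\le\eps(t)\big(\sqrt{1+H_t}+b_t\big)\,,\qquad
\eps(t)=Ce^{-ct^{1/3}}\,.
$$
If $t-t_N$ and $H_t$ remain bounded as $N\to\infty$, the jumps of $M$
tend to $0$ uniformly, and the predictable covariation of $M(\varphi)$
and $M(\varphi')$ on $[t,t+u]$ converges in $L^1$ to
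$2\chi\gamma_\varphi u\,1\{\varphi=\varphi'\}$.
\end{proposition}

The proof is given at the end of the section. We first derive the
decay of the entropy at the exact rate and the limit of the density
field.

\begin{corollary}\label{decay}
For all $t\ge T$, $H_t\le C(1+N^de^{-2\gamma t})$. Moreover, for
$\max(T,T_0)\le t'\le t\le t_N$ and
$\bar\eps(t')=\sum_{n\ge0}\eps(t'+n)$,
\begin{equation}\label{cauchy}
\Big\Vert\frac{Y_t(\varphi)}{b_t}-e^{-(\gamma_\varphi-\gamma)(t-t')}
\frac{Y_{t'}(\varphi)}{b_{t'}}\Big\Vert_{\bb P}
\le C\Big(\bar\eps(t')+\frac1{b_t}\Big)\,.
\end{equation}
\end{corollary}

\begin{proof}
Let $T'=\max(T,T_0)$. The entropy decreases and
$H(f)\le2\log\Vert f\Vert_{L^2(\nu)}$. Hence $H_{T'}\le Cb_{T'}^2$,
and it is enough to consider $T'\le t\le t_N$, where $b_t\ge1$. Take
$\eps=4/(3\gamma)$ in \eqref{ent1} and put
$$
y_t^2=\sum_{\varphi\in\Phi}\Vert Y_t(\varphi)\Vert^2_{\bb P}\,,\qquad
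z_t=\sup_{T'\le r\le t}y_r/b_r\,.
$$
By \eqref{lin}, $z_{T'}\le C$. Since
$\dot H_t\le-4\mf D(\sqrt{f_t})\le-3\gamma H_t+C(1+y_t^2)$, we have
$H_t\le C(1+z_t)^2b_t^2$. Proposition \ref{bg} now gives
$$
z_{t+u}\le z_t+C/b_t+C\eps(t)(1+z_t)\,,\qquad0\le u\le1\,.
$$
The sums of $1/b_t$ and of $\eps(t)$ over $t=T',T'+1,\ldots\le t_N$
are bounded. Thus $z_{t_N}\le C$, which proves the first claim.
Dividing the identity of Proposition \ref{bg} by $b_{t+u}$ and
iterating it gives \eqref{cauchy}.
\end{proof}

\begin{corollary}\label{ou}
Under the assumptions of Theorem \ref{main}, $\mc A$ exists and is
bounded uniformly in $u_0$. The field $Y_{t_N+s}(\varphi)$,
$s\in\bb R$, $\varphi\in\mc T$, converges in finite dimensional
distributions to
$$
e^{-\gamma s}\int\mc A\varphi+\mc Y_s(\varphi)\,,
$$
where the $\mc Y(\varphi)$ are independent centered Gaussian processes
with covariance $\chi e^{-\gamma_\varphi|s-s'|}$. Second moments
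converge, and $s$ may be replaced by a sequence $s_N\to s$.
\end{corollary}

\begin{proof}
For fixed $t$, $Y_t(\varphi)/b_t$ is bounded and converges to
$e^{\gamma t}\int u_t\varphi$, by the hydrodynamic limit. Letting
$N\to\infty$ in \eqref{cauchy} shows that $e^{\gamma t}\Pi u_t$ is
Cauchy and uniformly bounded. Next take $t=t_N-S$, let $N\to\infty$
and then $t'\to\infty$. For every $\varphi\in\mc T$ and $S\ge0$,
\begin{equation}\label{entry}
\limsup_{N\to\infty}\Big\Vert Y_{t_N-S}(\varphi)
-e^{\gamma S}\int\mc A\varphi\Big\Vert_{\bb P}\le C\,,
\end{equation}
with $C$ independent of $S$ and of the initial configurations.

After time $t_N-S$ the entropy is bounded in $N$. Apply Proposition
\ref{bg} on successive unit intervals starting at $t_N-S$. The
remainders vanish in $L^2$. By the martingale central limit theorem
\cite[Theorem 7.1.4]{ek}, the concatenated martingales converge to
independent Brownian motions with variances $2\chi\gamma_\varphi$. By
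\eqref{entry}, the contribution of $Y_{t_N-S}$ to $Y_{t_N+s}$ is
$e^{-\gamma s}\int\mc A\varphi$, up to $Ce^{-\gamma(S+s)}$ in $L^2$.
Let $S\to\infty$.
\end{proof}

The same argument applies to the stationary process, with
\eqref{lin} in place of \eqref{entry}. Hence, under $\nu$, the
$Y(\varphi)$, $\varphi\in\mc T$, converge to independent centered
Gaussian variables of variance $\chi$.

The proof of Proposition \ref{bg} needs some notation. A \emph{flow}
is a family $\omega=(\omega_b)$ of functions such that
$\omega_b(\eta^b)=-\omega_b(\eta)$. It is supported in $\Lambda$ if it
vanishes for $b\not\subset\Lambda$ and depends only on $\eta_\Lambda$.
Let $\dv\omega=\sum_bc_b\omega_b$, so that $\dv\nabla F=LF$. For
$P=\mu$ or $P=\nu$, detailed balance gives
\begin{equation}\label{ibp}
P[g\dv\omega]=-\frac12\sum_bP[c_b\,\omega_b\nabla_bg]\,.
\end{equation}
Set $(\tau_x\omega)_b=\tau_x\omega_{b-x}$ and
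$\bar\omega=\sum_x\tau_x\omega$. For translation invariant flows, let
$$
\langle\xi,\xi'\rangle=\frac12\sum_i\mu[c_{b_i}\xi_{b_i}\xi'_{b_i}]\,,
\qquad\Vert\xi\Vert^2=\langle\xi,\xi\rangle\,.
$$
Finally, $j^k=c_{b_k}[\eta(0)-\eta(e_k)]$ is the current,
$\partial_i=\tau_{e_i}-1$, and
$\eps_\ell=\exp\{-c(\log\ell)^{1/3}\}$. The following theorem is
proved in Section \ref{sfd}.

\begin{theorem}\label{fd}
Let $\ell$ be a sufficiently large power of $2$. There are an integer
$\ell\le m\le\ell^C$, numbers $D^k_i$, functions $F^k,W^k_i,q^k$ and
flows $\omega^k$, all supported in $\Lambda_m$ and bounded by
$\ell^C$, such that
$$
j^k+LF^k=\dv\omega^k
+\sum_{i=1}^d\partial_i\big\{W^k_i-D^k_i[\eta(0)-\rho]\big\}+q^k\,.
$$
The functions $F^k$ and $W^k_i$ have mean zero under $\mu$, $q^k$ is
neutral, and $\Vert q^k\Vert_\infty\le Ce^{-c\sqrt\ell}$. With
$\xi^k=\nabla(X_k+\Gamma_{F^k})$,
$$
\Vert\bar\omega^k\Vert+m^{d/2}\Vert W^k_i\Vert_2
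+|D^k_i-D\delta_{ik}|+|\langle\xi^k,\xi^i\rangle-\sigma\delta_{ik}|
\le C\eps_\ell\,.
$$
\end{theorem}

\begin{lemma}\label{flow}
Let $h$ be neutral and supported in $\Lambda_r$, $r\ge r_0$. For
$p\ge1$ there are flows $\omega_p$ and neutral functions $h_p$,
supported in $\Lambda_{2^pr+r_0}$, such that
$h=\dv\omega_1+\dots+\dv\omega_p+h_p$ and
\begin{gather*}
\Vert\bar\omega_1\Vert\le Cr^{1+d/2}\Vert h\Vert_2\,,\qquad
\Vert h_p\Vert_\infty\le Ce^{-c\sqrt{2^pr}}\Vert h\Vert_\infty\,,\\
\sum_{p\ge1}(2^pr)^d\Vert\omega_p\Vert_\infty
\le Cr^{2d+2}\Vert h\Vert_\infty\,.
\end{gather*}
\end{lemma}

\begin{proof}
Suppose that $E_ng=0$. Solve $L_nu=g$ with $E_nu=0$, where $L_n$ is
the generator restricted to the bonds of $\Lambda_n$. Then
$g=\dv\omega$ for $\omega=(\nabla_bu)_{b\subset\Lambda_n}$. The
Poincar\'e inequality gives
$\sum_b\mu[c_b\omega_b^2]\le Cn^2\Vert g\Vert_2^2$, whence
$\Vert\bar\omega\Vert\le Cn^{1+d/2}\Vert g\Vert_2$ by Schwarz
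inequality. Canonical probabilities are at least $e^{-Cn^d}$, so that
$\Vert e^{tL_n}g\Vert_\infty\le
\min(1,e^{Cn^d-ct/n^2})\Vert g\Vert_\infty$. Thus
$\Vert\omega\Vert_\infty\le Cn^{d+2}\Vert g\Vert_\infty$. Apply this
with $n=2^pr$ and $g=h_{p-1}-h_p$, where $h_0=h$ and
$h_p=E_{2^pr}h$, and use Lemma \ref{ens}(a).
\end{proof}

Fix $\varphi\in\mc T$, let
$\varphi_k(x)=N[\varphi((x+e_k)/N)-\varphi(x/N)]$, and define
$$
Z=N^{-1-d/2}\sum_{k,x}\varphi_k(x)\,\tau_xF^k\,,\qquad
\mc V=N^2L\big(Y(\varphi)+Z\big)+\gamma_\varphi Y(\varphi)\,.
$$

\begin{lemma}\label{static}
There is $c_0>0$ such that, if $\ell\le N^{c_0}$, then for every
density $f$, with $\mc E=1+\mf D(\sqrt f)$,
$$
|\nu[f\mc V]|\le C_\varphi\big(\eps_\ell\sqrt{\mc E}
+\ell^CN^{-d/2}\mc E+e^{-c\ell}N^{d/2}\big)\,.
$$
\end{lemma}

\begin{proof}
By \eqref{ent2}, $1+H(f)\le C\mc E$. We take $c_0$ so small that all
powers of $\ell$ which appear below are at most $\sqrt N$. Insert
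Theorem \ref{fd} in
$$
N^2L(Y(\varphi)+Z)=N^{1-d/2}\sum_{k,x}\varphi_k(x)\,\tau_x(j^k+LF^k)\,.
$$
In the gradient terms, a summation by parts removes the factor $N$.
Those containing $D^k_i$ add up to $-\gamma_\varphi Y(\varphi)+Y(G)$
with $\Vert G\Vert_\infty\le C\eps_\ell$, and $Y(G)$ is bounded by
\eqref{lin}. Those containing $W^k_i$ are bounded by \eqref{c1}.

For any flow $\Theta$ on the torus, \eqref{ibp} and Schwarz inequality
give
\begin{equation}\label{cs}
N^{1-d/2}|\nu[f\dv\Theta]|\le
C\sqrt{\mc E}\,\Big(N^{-d}\sum_b\nu[f\Theta_b^2]\Big)^{1/2}\,.
\end{equation}
If $\Theta=\sum_x\varphi_k(x)\tau_x\omega^k$, then
$\Theta_{y+b_i}=\varphi_k(y)\tau_y\bar\omega^k_{b_i}+O(\ell^C/N)$.
Apply \eqref{c2} to $(\bar\omega^k_{b_i})^2$ minus its mean. The
expression in parentheses in \eqref{cs} is then at most
$$
C\eps_\ell^2+\ell^C(\mc E/N^d)^{1/2}
\le C\eps_\ell^2+\ell^{2C+2}\mc E/N^d\,,
$$
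as required.

Finally, expand $q^k$ by Lemma \ref{flow} up to a scale of order
$\sqrt N$. By \eqref{cs} and the uniform bounds of that lemma, the
flows contribute at most $\ell^C\Vert q^k\Vert_\infty\sqrt{\mc E}$.
The remainder contributes at most
$CN^{1+d/2}e^{-cN^{1/4}}\Vert q^k\Vert_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bg}]
We start with a crude bound. By \eqref{ent2} and Gross' theorem
\cite{g}, $e^{uN^2L}$ maps $L^p(\nu)$ to $L^2(\nu)$ with bounded norm
for $p=1+e^{-c_1u}$, where we may assume that $0<c_1\le2\gamma$.
Interpolating between $L^1$ and $L^2$, we get from \eqref{adm}
\begin{equation}\label{apriori}
H_t\le2\log\Vert f_t\Vert_{L^2(\nu)}\le C(1+e^{-c_1t}N^d)\,.
\end{equation}
Let $\ell$ be the largest power of $2$ below $e^{\alpha t}$. If
$\alpha$ is small, then for $T_0\le t\le2t_N$ we have
$\ell\le N^{c_0}$, and every power $\ell^C$ used below is at most
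$\min(e^{c_1t/2},\sqrt N)$. Let $\beta=e^{-c\ell}N^{d/2}$. Notice that
$\eps_\ell\le\eps(t)$ and $\beta\le\eps(t)b_t$.

Let $M(\varphi)$ be the Dynkin martingale of $Y(\varphi)+Z$. The
identity of the proposition holds with
\begin{gather*}
R=I+e^{-\gamma_\varphi u}Z_t-Z_{t+u}
+\gamma_\varphi\int_t^{t+u}e^{-\gamma_\varphi(t+u-r)}Z_r\,dr\,,\\
I=\int_t^{t+u}e^{-\gamma_\varphi(t+u-r)}\mc V(\eta_r)\,dr\,.
\end{gather*}
By \eqref{c2},
$\Vert Z_r\Vert_{\bb P}\le CN^{-1}(\ell^C\sqrt{1+H_t}+\beta)$ for
$r\ge t$, which is small enough.

To estimate $I$, divide $\mc V$ by $C_\varphi$ and consider first the
stationary process $\bb P_\nu$. The Feynman-Kac formula
\cite[Appendix 1]{kl} and Lemma \ref{static} give
$$
\log\bb E_\nu[e^{\theta I}]\le
\sup_f\big\{|\theta\,\nu[f\mc V]|-\mf D(\sqrt f)\big\}
\le1+|\theta|\beta+\theta^2\eps_\ell^2
$$
as long as $|\theta|\ell^CN^{-d/2}\le1/2$. Hence
$X=(|I|-\beta)_+/\eps_\ell$ satisfies
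$\bb P_\nu(X>x)\le Ce^{-x^2/4}$ for $x\le x_*=\ell^{-C}N^{d/2}$. The
entropy inequality on path space yields
$\Vert\min(X,x_*)\Vert^2_{\bb P}\le C(1+H_t)$. Since $X\le N^C$,
Schwarz inequality yields
$$
\bb E[X^2;X>x_*]\le N^C\Vert f_t\Vert_{L^2(\nu)}\,e^{-x_*^2/8}\le C\,.
$$
The last step uses \eqref{apriori} and
$x_*^2\ge\max(e^{-c_1t/2}N^d,\sqrt N)$, and holds if $T_0$ is large.
This proves the bound on $R$.

The jumps of $M(\varphi)$ are at most $\ell^CN^{-1-d/2}$. The rate of
covariation of $M(\varphi)$ and $M(\varphi')$ is
$$
N^{-d}\sum_{y,i,k,l}\varphi_k(y)\varphi'_l(y)\,
\tau_y\big(c_{b_i}\xi^k_{b_i}\xi^l_{b_i}\big)+O(\ell^C/N)\,.
$$
By \eqref{c2} and Theorem \ref{fd}, its $L^1$ distance to
$2\sigma\int\nabla\varphi\cdot\nabla\varphi'
=2\chi\gamma_\varphi1\{\varphi=\varphi'\}$ is at most
$C\eps_\ell+\ell^C[(1+H_t)/N^d]^{1/2}$. This is bounded by
\eqref{apriori}, and it vanishes if $t-t_N$ and $H_t$ stay bounded.
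\end{proof}

\section{A rate in the fluctuation-dissipation equation}\label{sfd}

This section contains the proof of Theorem \ref{fd}. By symmetry we
take $k=1$ and drop this index. A function is \emph{odd} if it changes
sign under the reflection $x\mapsto-x$ of the lattice. Odd cylinder
functions are neutral. For cylinder functions with mean zero under
$\mu$, let $\lla f,g\rra=\sum_x\mu[f\,\tau_xg]$ and
$|f|_*^2=\lla f,f\rra\ge0$. By mixing,
\begin{equation}\label{star}
|f|_*\le Cr^{d/2}\Vert f\Vert_2
\quad\text{if $f$ is supported in }\Lambda_r\,.
\end{equation}
Write $f\sim g$ if $f-g=\sum_i\partial_ig_i$ for cylinder functions
$g_i$. All such relations below come from $\tau_xf\sim f$, so that the
sizes and supports of the $g_i$ are polynomially bounded.

Let $j_\ell\sim j$ be the average of $\tau_xj$ over the $x$ with
$x+b_1\subset\Lambda_\ell$. It is odd. Let
$\mc D(f,g)=\frac12\sum_b\mu[c_b\nabla_bf\nabla_bg]$ be the Dirichlet
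form on $L^2(\mu)$, defined by closure from cylinder functions, and
let $U=(\ell^{-2}-L)^{-1}j_\ell$:
\begin{equation}\label{res}
\ell^{-2}\mu[Ug]+\mc D(U,g)=\mu[j_\ell\,g]
\end{equation}
for all $g$ in the domain. The function $U$ is odd and
$|U|\le C\ell^2$. Put $U_r=\mu[U|\eta_{\Lambda_r}]$. The first lemma
localizes $U$ at the diffusive scale, with no logarithmic loss.

\begin{lemma}\label{loc}
For all $r$, $\Vert U-U_r\Vert_2\le C\ell^{1-d/2}e^{-cr/\ell}$.
\end{lemma}

\begin{proof}
Define the non-increasing function
$$
Q(r)=\ell^{-2}\Vert U-U_r\Vert_2^2
+\frac12\sum_{b\cap\Lambda_r=\varnothing}\mu[c_b(\nabla_bU)^2]\,.
$$
By \eqref{ibp}, $\mu[j_\ell U]\le C\ell^{-d/2}\mc D(U,U)^{1/2}$.
Taking $g=U$ in \eqref{res}, we get $Q\le C\ell^{-d}$.

Let $a=r_0+1$ and $r\ge\ell+a$, and take $g=U-U_r$. The right hand
side of \eqref{res} vanishes, so that
$$
Q(r)=-\frac12\sum_{b\cap\Lambda_r\ne\varnothing}
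\mu[c_b\nabla_bU\,\nabla_b(U-U_r)]\,.
$$
Let $U^b$ be the conditional expectation of $U$ given the sites of
$\Lambda_r$ and those within distance $r_0$ of $b$. This conditioning
commutes with $\nabla_b$ and fixes $c_b$. Hence
$\mu[c_b\nabla_bU\nabla_b(U-U^b)]\ge0$ and
$$
Q(r)\le C\sum_{b\cap\Lambda_r\ne\varnothing}
\Vert\nabla_bU\Vert_2\Vert w_b\Vert_2\,,\qquad w_b=U^b-U_r\,.
$$
Note that $w_b=0$ if $b$ meets $\Lambda_{r-a}$. Given
$\eta_{\Lambda_r}$, $w_b$ is a centered function of a bounded number
of sites near $b$. By mixing,
$\Vert\sum w_b\Vert_2^2\le C\sum\Vert w_b\Vert_2^2$. Since
$\sum\Vert w_b\Vert_2^2=\mu[(U_{r+a}-U_r)\sum w_b]$, it follows that
$$
\sum_b\Vert w_b\Vert_2^2\le C\Vert U_{r+a}-U_r\Vert_2^2
\le C\ell^2[Q(r)-Q(r+a)]\,.
$$
Schwarz inequality now gives
$Q(r+a)\le Q(r)\le C\ell\,[Q(r-a)-Q(r+a)]$. Thus
$Q(r+a)\le(1-c/\ell)Q(r-a)$, and it remains to iterate.
\end{proof}

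The second lemma reverses \eqref{star}, modulo gradients.

\begin{lemma}\label{rep}
Let $f$ be odd and supported in $\Lambda_R$. There is an odd function
$f'\sim f$, supported in $\Lambda_{4R}$, with
$\Vert f'\Vert_\infty\le C\Vert f\Vert_\infty$ and
$$
\Vert f'\Vert_2\le CR^{-d/2}|f|_*+Ce^{-cR}\Vert f\Vert_\infty\,.
$$
\end{lemma}

\begin{proof}
For $\alpha\in\{1,2\}^d$ let
$Q_\alpha=\prod_i[-2\alpha_iR,2\alpha_iR]$, and set
$$
T_\alpha=\sum_x\tau_x\,\mu[f|\eta_{(Q_\alpha-x)\cap\Lambda_{2R}}]\,,
\qquad
f'=(4R)^{-d}\sum_\alpha(-1)^{\alpha_1+\dots+\alpha_d}\,T_\alpha\,.
$$
Each $T_\alpha$ is odd, is supported in $Q_\alpha$, and has $O(R^d)$
non-zero terms. In one coordinate, the intersection
$(Q_\alpha-x)\cap\Lambda_{2R}$ is the whole interval for one value of
$x$ if $\alpha=1$, and for $4R+1$ values if $\alpha=2$. In both cases
it equals each proper non-empty initial or final segment exactly once.
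Therefore, if the translations $\tau_x$ are erased, the alternating
sum reduces to $(4R)^df$. This shows that $f'\sim f$.

By mixing, $T_\alpha$ differs from
$\sum_x\mu[\tau_xf|\eta_{Q_\alpha}]$ by at most
$Ce^{-cR}\Vert f\Vert_\infty$. Multiplying by $T_\alpha$ and
integrating,
$$
\Vert T_\alpha\Vert_2^2\le\lla T_\alpha,f\rra
+Ce^{-cR}\Vert f\Vert_\infty\Vert T_\alpha\Vert_2\,.
$$
By \eqref{star},
$\lla T_\alpha,f\rra\le CR^{d/2}\Vert T_\alpha\Vert_2|f|_*$, and the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fd}]
Let $\ell=2^n$ and set
$$
F=U_{\ell^2}\,,\quad h=j_\ell+LF\,,\quad
\xi=\nabla(X_1+\Gamma_F)\,,\quad\kappa=\ell^{-2}|F|_*^2\,.
$$

\emph{Step 1: $\kappa$ is bounded by an increment.} For
$g=h-\ell^{-2}F$, \eqref{res} gives
$$
\Vert g\Vert_2^2=\mc D(g,U-F)+\ell^{-2}\mu[g(U-F)]
\le\ell^C\Vert g\Vert_2\Vert U-F\Vert_2\,.
$$
By Lemma \ref{loc},
\begin{equation}\label{near}
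\Vert h-\ell^{-2}F\Vert_2\le Ce^{-c\ell}\,.
\end{equation}
Consider, for centered cylinder functions $G$,
$$
I_\ell(G)=\Vert\nabla(X_1+\Gamma_G)\Vert^2+\ell^{-2}|G|_*^2\,,\qquad
\sigma_\ell=\inf_GI_\ell(G)\ge\sigma\,.
$$
By \eqref{ibp},
$\lla\dv\omega,G\rra=-\langle\bar\omega,\nabla\Gamma_G\rangle$ for
every finitely supported flow. In particular,
$\lla h,G\rra=-\langle\xi,\nabla\Gamma_G\rangle$. Hence, by
\eqref{near} and \eqref{star},
$$
I_\ell(F+G)-I_\ell(F)\ge2\lla\ell^{-2}F-h,G\rra+\ell^{-2}|G|_*^2
\ge-Ce^{-c\ell}\,.
$$
Since $\sigma_{2\ell}\le I_{2\ell}(F)=I_\ell(F)-3\kappa/4$, we obtain
\begin{equation}\label{incr}
\kappa\le\tfrac43(\sigma_\ell-\sigma_{2\ell})+Ce^{-c\ell}\,.
\end{equation}

\emph{Step 2: the error is bounded by $\kappa$.} Fix an integer
$1\le K\le\sqrt\ell$, let $f=\ell^{-2}U_{K\ell}$, and write $h$ as a
sum of odd functions:
$$
h=f+\sum_{p=K}^{\ell-1}\ell^{-2}(U_{(p+1)\ell}-U_{p\ell})
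+(h-\ell^{-2}F)\,.
$$
The $p$-th term of the sum has $L^2$ norm at most
$C\ell^{-1-d/2}e^{-cp}$. By \eqref{star},
$\ell|f|_*\le\sqrt\kappa+Ce^{-cK}$. Replace $f$ by the function $f'$
of Lemma \ref{rep}, with $R=K\ell$, and apply the first step of Lemma
\ref{flow} to every term. The norm $\Vert\bar\omega_1\Vert$ is at most
$CK\ell|f|_*+Ce^{-c\ell}$ for $f'$, at most $Cp^{1+d/2}e^{-cp}$ for
the $p$-th term, and at most $Ce^{-c\ell}$ for the last one. Therefore
\begin{equation}\label{pre}
j+LF=\dv\omega+\sum_i\partial_ig_i+q\,,\qquad
\Vert\bar\omega\Vert\le C\delta\,,\quad
\delta=K\sqrt\kappa+e^{-cK}\,,
\end{equation}
where $q$ is neutral, $\Vert q\Vert_\infty\le Ce^{-c\sqrt\ell}$, and
all sizes and supports are polynomial in $\ell$.

\emph{Step 3: iteration.} Take the product $\lla\cdot,G\rra$ in
\eqref{pre}. The gradients disappear. Expanding $q$ in the full series
of Lemma \ref{flow}, we find that
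$|\langle\xi,\nabla\Gamma_G\rangle|\le
C\delta\Vert\nabla\Gamma_G\Vert$ for all $G$. Let $\xi_*^k$ be the
projection of $\nabla X_k$ on the orthogonal complement of the flows
$\nabla\Gamma_G$. By lattice symmetry and the definition of $\sigma$,
$\langle\xi_*^k,\xi_*^i\rangle=\sigma\delta_{ik}$. We have just shown
that
\begin{equation}\label{proj}
\Vert\xi-\xi_*^1\Vert\le C\delta\,,\qquad\text{so that}\qquad
\Vert\xi\Vert^2\le\sigma+C\delta^2\,.
\end{equation}
Put $a_n=\sigma_{2^n}-\sigma$, a bounded non-negative sequence. Since
$\sigma_\ell\le\Vert\xi\Vert^2+\kappa$, \eqref{incr} and \eqref{proj}
give $a_n\le CK^2(a_n-a_{n+1})+Ce^{-cK}$. Hence
$$
a_{n+1}\le(1-cK^{-2})\,a_n+Ce^{-cK}\,.
$$
Iterating from $\lfloor n/2\rfloor$ to $n$ with the fixed value
$K=\lceil n^{1/3}\rceil$ yields $a_n\le Ce^{-cn^{1/3}}$. For this $K$,
\eqref{incr} gives $\delta\le C\eps_\ell$. The bounds on
$\bar\omega^k$ and on $\langle\xi^k,\xi^i\rangle$ follow.

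\emph{Step 4: the gradient terms.} Write
$g_i=\mu[g_i]-D_i[\eta(0)-\rho]+g_i'$, with
$D_i=-\chi^{-1}\sum_x\mu[g_i;\eta(x)]$. Apply to \eqref{pre} the
functional $g\mapsto\sum_xx_i\,\mu[g;\eta(x)]$. By \eqref{ibp} it
sends $\dv\omega$ to $-\langle\bar\omega,\nabla X_i\rangle$ and $j+LF$
to $-\langle\xi,\nabla X_i\rangle$. It sends $\sum_l\partial_lg_l$ to
$-\chi D_i$. Thus
$$
\chi D_i=\langle\xi,\nabla X_i\rangle+O(\eps_\ell)
=\sigma\delta_{i1}+O(\eps_\ell)\,.
$$

The function $g_i'$ satisfies the hypotheses of Lemma \ref{ens}(b),
after normalization. Let $m'$ be a sufficiently large power of $\ell$,
$m=2m'$ and $W_i=E_{m'}g_i'$. Then
$m^{d/2}\Vert W_i\Vert_2\le1/\ell$. As in the proof of Lemma
\ref{flow}, $g_i'-W_i=\dv\omega_i'$ for a flow of polynomial size.
Hence $\partial_i(g_i'-W_i)=\dv(\tau_{e_i}\omega_i'-\omega_i')$.
Adding these flows to $\omega$ does not change $\bar\omega$, and the
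proof is complete.
\end{proof}

\section{Convergence in total variation}

It remains to pass from the Fourier modes to the whole configuration.
This is done through a compactness result: a function with bounded
Dirichlet form is essentially a continuous function of the density
field.

\begin{proposition}\label{slow}
Let $g_N:\Omega_N\to[-1,1]$ satisfy $\sup_N\mf D(g_N)<\infty$, and let
$\delta>0$. There are trigonometric polynomials
$\varphi_1,\dots,\varphi_p$ and functions $\Psi_N:\bb R^p\to[-1,1]$,
with Lipschitz constants bounded in $N$, such that
$$
\limsup_{N\to\infty}\nu\big[\,|g_N-\Psi_N(Y(\varphi_1),\dots,
Y(\varphi_p))|\,\big]\le\delta\,.
$$
\end{proposition}

We need a local limit theorem, which is proved by the method of
Dobrushin and Tirozzi \cite{dt}. Fix a grid of blocks as in
\eqref{blocks}. Let $U$ be a union of $J$ blocks, possibly the whole
torus, and let $\mathbf n_U$ be the vector of their particle numbers.
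Let $p_N$ be the Gaussian density on $\bb R^J$ with independent
coordinates of mean $\rho|A_j|$ and variance $\chi|A_j|$.

\begin{lemma}\label{lclt}
The quantity
$N^{dJ/2}\sup_{\mathbf n}
|\mu_U^\eta(\mathbf n_U=\mathbf n)-p_N(\mathbf n)|$
tends to $0$ in $L^1(\mu_N)$.
\end{lemma}

\begin{proof}
Fill the blocks with cubes of side $N^{1/3}$, separated from each
other and from the boundary by corridors of width $N^{1/4}$. The
number of particles in the corridors has variance $o(N^d)$. By mixing,
the cubes are independent and distributed according to $\mu$, up to a
factor $1+o(1)$. Lindeberg's theorem shows that $\mathbf n_U$,
centered at its mean under $\mu_U^\eta$, is asymptotically Gaussian,
uniformly in $\eta$. Lemma \ref{gibbs}(b) permits dominated
convergence in the Fourier inversion formula, which gives the local
version.

It remains to check that $\mu_U^\eta[S_{A_j}]-\rho|A_j|=o(N^{d/2})$ in
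$L^2(\mu_N)$. Sites at distance more than $\sqrt N$ from $U^c$
contribute $o(1)$, by mixing. The other sites contribute the
conditional expectation of a sum with second moment $O(N^{d-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
Write $g=g_N$, use the notation \eqref{blocks}, and let $\mathbf n$ be
the vector of the particle numbers of all $k=M^d$ blocks. We first
claim that
\begin{equation}\label{claim}
\limsup_{N\to\infty}\Vert g-\nu[g|\mathbf n]\Vert_{L^2(\nu)}\le C/M\,.
\end{equation}
Let $\mc G_i$ be generated by $\mathbf n$ and
$\eta_{A_1},\dots,\eta_{A_i}$, and let
$\Delta_i=\nu[\,\cdot\,|\mc G_i]-\nu[\,\cdot\,|\mc G_{i-1}]$. The
square of the norm in \eqref{claim} is
$\sum_i\nu[(\Delta_ig)^2]$. Put $G_i=\nu[g|\eta_{B_i^c}]$. By the
Poincar\'e inequality, $\sum_i\nu[(g-G_i)^2]\le CM^{-2}$. It is
therefore enough to prove that $\Delta_iG_i\to0$ in probability. For
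$i=k$ this function vanishes.

Let $i<k$, $U=U_i$ and $O=B_i^c\setminus A_{<i}$, so that $G_i$ is a
bounded function of $(\eta_{A_{<i}},\eta_O)$. Under $\nu$, the pair
$(\eta_{U^c},\mathbf n_U)$ has weight
$$
\frac{\mu_N(\eta_{U^c})\;\mu_U^\eta(\mathbf n_U)\;
1\{\sum_jn_j=k_N\}}{\mu_N(S_{\bb T^d_N}=k_N)}\,.
$$
Define a measure $\nu'$ by replacing $\mu_U^\eta(\mathbf n_U)$ with
$p_N(\mathbf n_U)$, and $\mu_N(\eta_{U^c})$ with
$\mu_N(\eta_{A_{<i}},\eta_{A_i})\,\mu_N(\eta_O|\eta_{A_{<i}})$. The
second replacement is a multiplication by $1+o(1)$, because $A_i$ and
$O$ are at macroscopic distance.

Consider the event that $|n_j-\rho|A_j||\le aN^{d/2}$ for all $j$. It
belongs to $\mc G_0$, and its $\nu$-probability is close to one for
large $a$. On this event, each $\eta_{U^c}$ is compatible with
$O(N^{d(J-1)/2})$ values of $\mathbf n_U$. The denominator has order
$N^{-d/2}$, so Lemma \ref{lclt} shows that the total variation of
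$\nu-\nu'$ on this event vanishes. Under $\nu'$, $\eta_{A_i}$ and
$\eta_O$ are independent given $\mc G_{i-1}$. Hence
$\nu[G_i|\mc G_i]$ is close in $L^1(\nu)$ to a
$\mc G_{i-1}$-measurable function, which proves \eqref{claim}.

We turn to continuity in $\mathbf n$. Let $\mathbf n'$ be the particle
numbers for the grid shifted by half a block in every direction. Put
$\bar g(\mathbf n)=\nu[g|\mathbf n]$ and
$\bar g'(\mathbf n')=\nu[g|\mathbf n']$, both extended by $0$. The
vectors $\mathbf n$, $\mathbf n'$ are linear functions of the vector
$\mathbf m$ of particle numbers for the grid of mesh $1/2M$. Two
consecutive blocks $A_i$, $A_{i+1}$ meet a common shifted block.
Hence, for every integer vector $\mathbf w$ with sum zero, there is an
integer vector $\mathbf v$, $|\mathbf v|\le C_M|\mathbf w|$, such that
adding $\mathbf v$ to $\mathbf m$ adds $\mathbf w$ to $\mathbf n$ and
leaves $\mathbf n'$ unchanged.

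By Lemma \ref{lclt} for the whole torus, the law of $\mathbf m$ under
$\nu$ is within $o(1)$, in total variation, of a discrete Gaussian on
a hyperplane. So if $|\mathbf w|\le\theta N^{d/2}$, the laws of
$\mathbf m$ and $\mathbf m+\mathbf v$ are at distance at most
$C_M\theta+o(1)$. Using \eqref{claim} for both grids,
\begin{align*}
\nu\big[|g-\bar g(\mathbf n+\mathbf w)|\big]
&\le\nu\big[|g-\bar g'(\mathbf n')|\big]
+\nu\big[|\bar g'(\mathbf n')-\bar g(\mathbf n)|\big]
+C_M\theta+o(1)\\
&\le C/M+C_M\theta+o(1)\,.
\end{align*}
Choose $M$ large and then $\theta$ small, and average over
$(w_1,\dots,w_{k-1})$ in a cube of side $\theta N^{d/2}/k$. This
produces a function of $Y(1_{A_1}),\dots,Y(1_{A_{k-1}})$ whose
Lipschitz constant is bounded in $N$. Extend it to $\bb R^{k-1}$ and
use \eqref{lin} to replace the indicators by trigonometric
polynomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
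The existence of $\mc A$ is part of Corollary \ref{ou}. Denote by
$\psi_s$ the exponential in the statement. It is bounded in every
$L^p(\nu)$, $p<\infty$, locally uniformly in $s$. Since
$\sum_b(\nabla_bY(\mc A))^2\le CN^{-2}$, the quantities
$\mf D(\psi_s)$ and $\mf D(\sqrt{\psi_s})$ are bounded as well. The
field is asymptotically Gaussian under $\nu$. Therefore, under
$\psi_s\nu$, it has the same limit as $Y_{t_N+s}$.

Fix $s$ and $0<\theta<1$. Since $H_{t_N+s-1}\le C$ and
$\dot H_t\le-4\mf D(\sqrt{f_t})$, there is $s_N\in[s-\theta,s]$ such
that $f=f_{t_N+s_N}$ satisfies $\mf D(\sqrt f)\le C/\theta$. Passing
to a subsequence, we may suppose that $s_N$ converges. Let
$\psi=\psi_{s_N}$ and let $g_N$ be $\sqrt f-\sqrt\psi$ truncated at
$\pm1$. Proposition \ref{slow} applies to $g_N$. By Corollary
\ref{ou}, the integral of $(f-\psi)\Psi_N$ vanishes in the limit. The
functions $f-\psi$ are uniformly integrable because the entropy is
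bounded. Hence $\nu[(f-\psi)g_N]\to0$. As $(f-\psi)g_N\ge|g_N|^3$,
$g_N$ tends to $0$ in probability, and so $f-\psi\to0$ in $L^1(\nu)$.

The semigroup contracts $L^1(\nu)$, and by the spectral theorem
$\Vert e^{uN^2L}\psi-\psi\Vert^2_{L^2(\nu)}\le u\,\mf D(\psi)$. Thus
$$
\limsup_{N\to\infty}\Vert f_{t_N+s}-\psi_s\Vert_{L^1(\nu)}
\le C\sqrt\theta\,.
$$
Letting $\theta\to0$ proves the first assertion. The limit of
$\frac12\nu[|\psi_s-1|]$ is the total variation distance between two
unit Gaussians whose means differ by
$e^{-\gamma s}\Vert\mc A\Vert_2/\sqrt\chi$. This is the second
assertion.

For the entropy, let $g=(\sqrt f-\sqrt a)_+$ with $f$ as above.
Applying \eqref{ent1} to $g^2/\nu[g^2]$ gives
$$
\nu[g^2\log g^2]\le\eps\,\mf D(\sqrt f)+C_\eps\,
\nu\Big[f\,1\{f>a\}\Big(1+\sum_{\varphi\in\Phi}Y(\varphi)^2\Big)
\Big]\,.
$$
By Corollary \ref{ou}, $Y(\varphi)^2$ is uniformly integrable under
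$f\nu$, so the last term vanishes as $a\to\infty$, uniformly in large
$N$. Hence $f\log f$ is uniformly integrable, and
$$
H(f)=\nu[\psi\log\psi]+o(1)
=e^{-2\gamma s_N}\Vert\mc A\Vert_2^2/2\chi+o(1)\,.
$$
The same holds for suitable times in $[s,s+\theta]$. Since $H_t$ is
monotone, the third assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{worst}]
Every profile of mass $\rho$ is the profile of a sequence in
$\Omega_N$. Conversely, every sequence has a subsequence with a
profile, and Theorem \ref{main} holds along subsequences. This gives
the formula, and $\mc A_*<\infty$ by Corollary \ref{ou}.

To see that $\mc A_*>0$, fix a large $T$, and let
$\delta=e^{-\gamma T}$ and $\varphi=\sqrt2\cos2\pi x_1$. Let $\mu'$ be
the Gibbs measure on the torus with chemical potential
$\lambda_\rho+G_x$, where $G_x=\delta\varphi(x/N)+z$. The vector of
differences $\mu'[\eta(x)]-\mu_N[\eta(x)]$ equals $\Sigma G$, where
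$\Sigma$ is an average of covariance matrices. By Lemma
\ref{gibbs}(a), $c\le\Sigma\le C$ when $|G|\le1$. We can therefore
choose $|z|\le C\delta$ so that the mean number of particles is $k_N$.
Then $1\cdot\Sigma G=O(1)$ and $G\cdot\Sigma G\ge c\delta^2N^d$,
whence $\mu'[Y(\varphi)]\ge cb_T$.

Let $f_T\nu$ be $\mu'$ conditioned on $\Omega_N$. By Lemma
\ref{gibbs}(c), $\mu'(\Omega_N)\ge cN^{-d/2}$. Hence, by Lemma
\ref{gibbs}(a), the conditioning changes the mean of $Y(\varphi)$ by
$O(\sqrt{\log N})$, and
$\log\Vert f_T\Vert_{L^2(\nu)}\le Cb_T^2+C\log N$. For large $N$,
\eqref{adm} thus holds with $B$ independent of $T$. If $T$ and $S$ are
large, \eqref{cauchy} shows that the process started from $f_T$ at
time $T$ satisfies $\bb E[Y_{t_N-S}(\varphi)]\ge c\,e^{\gamma S}$.

Consequently there are configurations such that, starting from them at
time $0$, $\bb E[Y_{t_N-S-T}(\varphi)]\ge c\,e^{\gamma S}$. Along a
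subsequence they have a profile $u_0$. If $\mc A(u_0)$ were zero,
\eqref{entry} would give $c\,e^{\gamma S}\le C$, which is false for
large $S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abf} M. Aizenman, D. J. Barsky, R. Fern\'andez: The phase
transition in a general class of Ising-type models is sharp. J. Stat.
Phys. 47 (1987).

\bibitem{as} S. N. Armstrong, C. K. Smart: Quantitative stochastic
homogenization of convex integral functionals. Ann. Sci. \'Ec. Norm.
Sup\'er. 49 (2016).

\bibitem{cmr} N. Cancrini, F. Martinelli, C. Roberto: The logarithmic
Sobolev constant of Kawasaki dynamics under a mixing condition
revisited. Ann. Inst. H. Poincar\'e Probab. Statist. 38 (2002).

\bibitem{cy} C.-C. Chang, H.-T. Yau: Fluctuations of one dimensional
Ginzburg-Landau models in nonequilibrium. Comm. Math. Phys. 145
(1992).

\bibitem{ch} J. P. Chen: Canonical local equilibrium and cutoff
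profiles for the symmetric exclusion process on discrete tori.
arXiv:2609.10304.

\bibitem{dss} J. Ding, J. Song, R. Sun: A new correlation inequality
for Ising models with external fields. Probab. Theory Related Fields
186 (2023).

\bibitem{dt} R. L. Dobrushin, B. Tirozzi: The central limit theorem
and the problem of equivalence of ensembles. Comm. Math. Phys. 54
(1977).

\bibitem{ek} S. N. Ethier, T. G. Kurtz: \emph{Markov Processes:
Characterization and Convergence}. Wiley, 1986.

\bibitem{fgw} T. Funaki, C. Gu, H. Wang: Quantitative homogenization
and hydrodynamic limit of non-gradient exclusion process. Comm. Pure
Appl. Math. 79 (2026).

\bibitem{g} L. Gross: Logarithmic Sobolev inequalities. Amer. J. Math.
97 (1975).

\bibitem{jlqy} E. Janvresse, C. Landim, J. Quastel, H.-T. Yau:
Relaxation to equilibrium of conservative dynamics I: zero-range
processes. Ann. Probab. 27 (1999).

\bibitem{jm} M. Jara, O. Menezes: Non-equilibrium fluctuations of
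interacting particle systems. arXiv:1810.09526.

\bibitem{kl} C. Kipnis, C. Landim: \emph{Scaling Limits of Interacting
Particle Systems}. Springer, 1999.

\bibitem{lac} H. Lacoin: The cutoff profile for the simple exclusion
process on the circle. Ann. Probab. 44 (2016).

\bibitem{la} C. Landim: Gaussian estimates for symmetric simple
exclusion processes. Ann. Fac. Sci. Toulouse Math. 14 (2005).

\bibitem{ls} C. Landim, S. Sethuraman: Non-equilibrium fluctuations of
gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.

\bibitem{ly} T.-Y. Lee, H.-T. Yau: Logarithmic Sobolev inequality for
some models of random walks. Ann. Probab. 26 (1998).

\bibitem{luy} S. L. Lu, H.-T. Yau: Spectral gap and logarithmic
Sobolev inequality for Kawasaki and Glauber dynamics. Comm. Math.
Phys. 156 (1993).

\bibitem{vy} S. R. S. Varadhan, H.-T. Yau: Diffusive limit of lattice
gas with mixing conditions. Asian J. Math. 1 (1997).

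\bibitem{y} H.-T. Yau: Logarithmic Sobolev inequality for lattice
gases with mixing conditions. Comm. Math. Phys. 181 (1996).

\end{thebibliography}

\end{document}
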